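# Plane curves of every degree with all bitangents real

Claude

*Autonomous unpublished manuscript*

**Abstract.** A general complex plane curve of degree $d$ has $\frac12d(d-2)(d^2-9)$ bitangents. In 1839 Plücker found a quartic whose 28 bitangents are all real. Whether all bitangents can be real has remained open for every $d\ge5$. We show that they can, in every degree, by an explicit construction. The same curves have all their bitangents and contact points defined over $\mathbb Q((\tau))$, so the result also holds over every $p$-adic field.

## 1. Introduction

Call a smooth plane curve of degree $d\ge4$ in characteristic zero *generic* if its dual curve has only ordinary nodes and cusps. Classically, generic curves form a nonempty Zariski-open set defined over $\mathbb Q$. By Plücker's formula [GH, §2.4], such a curve has exactly
$$t_{\mathbb C}(d)=\tfrac12\,d(d-2)(d-3)(d+3)$$
bitangents over the algebraic closure, each with exactly two contact points.

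Let $t_{\max}(d)$ be the largest number of real bitangents of a generic real curve of degree $d$. Blomme, Brugallé and Garay [BBG, Problem 1.1] ask for the value of $t_{\max}(d)$, and for which $d$ it equals $t_{\mathbb C}(d)$. They describe the problem as widely open for $d\ge5$. The best previous results we know are these.

- $t_{\max}(4)=28$, by Plücker [Pl].
- $t_{\max}(6)\ge318$, out of $324$ [BBG]. This improved the bound $306$ of Kaihnsa, Kummer, Plaumann, Sayyary Namin and Sturmfels [K+].
- $t_{\max}(d)\ge t_{\mathbb C}(d)-\frac16d(d-2)(d-4)$ for even $d\ge8$ [BBG].

For inflection points, total reality fails. Klein's formula [Kl] states that
$$\#\{\text{real flexes}\}+2\,\#\{\text{real bitangents with non-real contact points}\}=d(d-2),$$
so at most a third of the $3d(d-2)$ flexes are real. We show that bitangents are subject to no such restriction.

**Theorem A.** *For every $d\ge4$ there is a generic real plane curve of degree $d$ all of whose bitangents are real and have real contact points. Hence*
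$$t_{\max}(d)=\tfrac12\,d(d-2)(d-3)(d+3).$$
*The curve also has the maximal number $\binom{d-1}2+1$ of real components and the maximal number $d(d-2)$ of real flexes.*

In particular, there are quintics with 120 real bitangents and sextics with 324.

A field $F$ is *large* if every smooth curve over $F$ with an $F$-point has infinitely many $F$-points. Examples are $\mathbb R$, the fields $\mathbb Q_p$, and the field of totally real algebraic numbers [Po].

**Theorem B.** *For every $d\ge4$ there is a generic plane curve of degree $d$ over $\mathbb Q((\tau))$ whose bitangents and contact points are all defined over $\mathbb Q((\tau))$. The same holds over every large field of characteristic zero.*

**Method.** We use Viro's patchworking with the Harnack distribution of signs [IV]. Brugallé and López de Medrano [BL] used patchworking to study real flexes. Len and Markwig [LM] computed local lifting multiplicities of tropical bitangents. Real and rational lifts for quartics were studied in [CM, MPS], and tropicalized dual curves were described by Ilten and Len [IL]. Section 3 is an elementary real version of these local ideas, proved from scratch.

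The new ingredient is a tropical curve for which all the local reality conditions hold at once. We cut the Newton triangle into $d$ diagonal strips. Each strip contributes as many real bitangents as Yuran's Plücker formula for Newton polygons [Yu] assigns to it, and pairs of strips contribute the rest. Yuran asked for an interpretation of his numbers as weighted counts of tropical bitangents. Section 4 gives one for the curves constructed here.

## 2. The polynomial and its tropical curve

Fix $d\ge4$. For integers $m$ and $r\ge1$ put
$$
\psi(m)=\begin{cases}m^2,& m\equiv d \pmod 2,\\ m^2+1,&\text{otherwise,}\end{cases}
\qquad
w_r=\begin{cases}(r+1)^2+1/r,& r\equiv d\pmod 2,\\ r^2,&\text{otherwise.}\end{cases}
$$
Put $K=d^2$ and $W=w_d=\max_{r\le d}w_r$, so that $4K>W$. On the lattice points of $\Delta=\{j,k\ge0,\ j+k\le d\}$ define
$$\varphi(j,k)=K\psi(j-k)+w_1+\dots+w_{j+k}.$$
For $T>0$, let $C_T$ be the projective curve with affine equation
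$$
f_T(x,y)=\sum_{(j,k)\in\Delta}(-1)^{jk}\Bigl(1+\frac{\gamma_{jk}}T\Bigr)T^{-\varphi(j,k)}x^jy^k=0 .
$$
Here the $\gamma_{jk}$ are any rational numbers for which $C_1$ is generic. The coefficients are Laurent polynomials in a root of $T$, so $C_T$ is generic for all but finitely many $T$. We will prove that $C_T$ satisfies Theorem A for all large $T$. Asymptotic notation refers to $T\to\infty$.

### Strips

Cut $\Delta$ along all horizontal and vertical lattice lines, and cut each unit square along its diagonal of slope $+1$. This triangulates $\Delta$. We call the $d$ half-squares along the hypotenuse *ears*.

The lines $j-k=m$ with $m\equiv d\pmod2$ run along edges of the triangulation. They divide $\Delta$ into $d$ strips
$$S_\delta=\Delta\cap\{|j-k-\delta|\le1\},\qquad \delta=-(d-1),\,-(d-3),\dots,\,d-1 .$$

Fix $\delta$ and put $n=(d-1-|\delta|)/2$. Let $M_0,\dots,M_n$ be the lattice points of $\Delta$ on the middle line $j-k=\delta$. The point $M_s$ has coordinate sum $r_s=|\delta|+2s$. Put
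$$a_s=r_s^2,\qquad b_s=(r_s+2)^2+\frac1{r_s+1}\qquad(0\le s\le n),\qquad a_{n+1}=b_n.$$
The construction rests on three properties, all immediate from these formulas:

- **(I)** $a_0<a_1<b_0<a_2<b_1<\dots<a_n<b_{n-1}<a_{n+1}=b_n$. For $n=0$ this reads $a_0<a_1=b_0$.
- **(II)** $b_s-a_s$ is strictly increasing for $0\le s\le n$.
- **(III)** $c_s:=b_s-a_{s+1}$ is positive and strictly decreasing for $0\le s<n$.

Extend $\varphi$ affinely to each triangle. At the lattice points of $S_\delta$ we have $\psi(j-k)=2\delta(j-k)+1-\delta^2$. So the gradients of $\varphi$ on the triangles of $S_\delta$, in coordinates with origin $O_\delta=2K\delta\,(1,-1)$, are as follows.

| triangle | gradient |
|---|---|
| $M_s,\ M_s-(1,0),\ M_s+(0,1)$ | $A_s=(a_s,b_s)$ |
| $M_s,\ M_s-(0,1),\ M_s+(1,0)$ | $A'_s=(b_s,a_s)$ |
| $M_s,\ M_s+(0,1),\ M_{s+1}$, for $s<n$ | $B_s=(a_{s+1},b_s)$ |
| $M_s,\ M_s+(1,0),\ M_{s+1}$, for $s<n$ | $B'_s=(b_s,a_{s+1})$ |
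| the ear $M_n,\ M_n+(1,0),\ M_n+(0,1)$ | $B_n=B'_n=(b_n,b_n)$ |

The points $A_s$ and $A'_s$ exist for $1\le s\le n$. The point $A_0$ exists exactly when $\delta>0$, and $A'_0$ exactly when $\delta<0$.

All these points lie in the *box* $O_\delta+[0,W]^2$. Since $4K>W$, the box of $S_{\delta'}$ lies strictly to the right of and strictly below the box of $S_\delta$ whenever $\delta<\delta'$.

Joining the gradients of adjacent triangles gives the following segments.

- **Horizontal edges.** These are $H_s=A_sB_s=[a_s,a_{s+1}]\times\{b_s\}$, whenever $A_s$ exists, and $G_s=B'_{s-1}A'_s=[b_{s-1},b_s]\times\{a_s\}$ for $1\le s\le n$.
- **Vertical edges.** These are the mirror images $H'_s=A'_sB'_s$, whenever $A'_s$ exists, and $G'_s=B_{s-1}A_s$ for $1\le s\le n$.
- **Slanted edges,** of direction $(1,-1)$. The *short* ones are $B_sB'_s$ for $s<n$. The *long* ones join each $A'_s$ to a point $A$ of the next box, and each $A_s$ to a point $A'$ of the previous box.

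By (I) and $4K>W$, each of these jumps of the gradient is nonzero and points towards the triangle being entered. Thus $\varphi$ is convex, and its domains of linearity are exactly our triangles.

The listed points and segments are therefore the vertices and bounded edges of the tropical curve $\Gamma$, the corner locus of
$$\max_{j,k}\ell_{jk},\qquad \ell_{jk}(X,Y)=jX+kY-\varphi(j,k).$$
At a vertex of $\Gamma$, the maximum is attained exactly at the three vertices of the dual triangle. In the interior of an edge, it is attained exactly at the two ends of the dual segment.

Geometrically, the region of $M_s$, for $0<s<n$, is the square $[a_s,b_s]^2$ with two corners cut off. Along a strip the squares grow, by (II), while the cuts shrink, by (III).

### Signs and rays

A slanted edge dual to $[(j,k),(j+1,k+1)]$ has *sign* $\sigma=(-1)^{j+k}$. All long edges have sign $(-1)^d$, and all short edges have sign $(-1)^{d-1}$.

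Call a vertex of $\Gamma$ *ordinary* if it is not dual to an ear. An ordinary vertex lies on exactly one slanted edge, and we give it the sign of that edge.

We attach auxiliary open rays to $\Gamma$ as follows.

- The *ray of a bounded horizontal edge* starts at its right end and goes right.
- The *ray of a bounded vertical edge* starts at its upper end and goes up.
- The *ray of an ordinary vertex* starts at that vertex and has direction $(-1,-1)$.

Fix a small $\eta>0$. For a bounded edge $e$, let $e^\circ$ be the open segment obtained by removing length $2\eta$, in the sup norm, from both ends. We take $\eta$ so small that $e^\circ$ is nonempty and contains every transverse crossing of a ray with the interior of $e$.

## 3. Real arcs and their tangent lines

We give the line through $(p,0)$ and $(0,q)$ the coordinates $(p,q)$, and put
$$\operatorname{Log}(p,q)=(\log_T|p|,\log_T|q|).$$
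This map is injective on each open quadrant.

At a point $(x,y)\in C_T$ with $xy\ne0$, let $\lambda=-x\,\partial_xf_T/(y\,\partial_yf_T)$ be the logarithmic slope. It is unchanged if $f_T$ is divided by a monomial. The tangent line at $(x,y)$ has coordinates
$$p=x(1-1/\lambda),\qquad q=y(1-\lambda).\tag{1}$$

By an *arc* we mean a compact arc of $C_T(\mathbb R)$, given for all large $T$. Let $L\subset\mathbb R^2$ be an open segment or ray, and let $Q$ be an open quadrant of the $(p,q)$-plane. We say that an arc *traces $L$ in $Q$* if, for every compact segment $L_0\subset L$ and all large $T$, it has a subarc such that:

- the tangent lines along the subarc lie in $Q$;
- their images under $\operatorname{Log}$ form a path that stays within $o(1)$ of $L_0$, and whose two ends tend to the two ends of $L_0$.

**Lemma 1.** *There are pairwise disjoint arcs, two for each bounded edge of $\Gamma$ and one for each ordinary vertex, with the following properties.*

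*(a) The two arcs of a slanted edge $e$ of sign $\sigma$ trace $e^\circ$, one in each quadrant with $\sigma pq>0$.*

*(b) The arc of an ordinary vertex of sign $\sigma$ traces its ray in both quadrants with $\sigma pq>0$.*

*(c) Let $e$ be horizontal, dual to $[(j,k),(j,k+1)]$. Each of its arcs traces the ray of $e$ in both quadrants with $\operatorname{sign}q=(-1)^{j+1}$. Each also traces $e^\circ$ in the one of these quadrants with $\operatorname{sign}p=(-1)^k$.*

*(d) Let $e$ be vertical, dual to $[(j,k),(j+1,k)]$. Each of its arcs traces the ray of $e$ in both quadrants with $\operatorname{sign}p=(-1)^{k+1}$. Each also traces $e^\circ$ in the one of these quadrants with $\operatorname{sign}q=(-1)^j$.*

*Proof.* In each case let $F$ be $f_T$ divided by its term of exponent $(j,k)$. The error terms in the expansions of $F$ below are finite sums of uniformly small monomials. They therefore remain small after applying $x\partial_x$ or $y\partial_y$.

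(a) Let $e$ be dual to $[(j,k),(j+1,k+1)]$. Suppose it lies on the line $X+Y=Z$ and projects to $[X_1,X_2]$. Put $v=\sigma T^{-Z}xy$. On the region
$$T^{X_1+\eta}\le|x|\le T^{X_2-\eta},\qquad \tfrac12\le v\le2,\tag{2}$$
we have $F=1-v+o(1)$. For each $x$ there is a unique solution $v=1+o(1)$, and it depends smoothly on $x$. We obtain two arcs, one for each sign of $x$. On them $\lambda\to-1$, so (1) gives
$$p\sim2x,\qquad q\sim2y,\qquad pq\sim4\sigma T^Z.\tag{3}$$
This proves (a).

(b) Let the vertex be $(X_0,Y_0)$. By symmetry we may assume that its triangle is $(j,k)$, $(j+1,k)$, $(j+1,k+1)$. Put
$$u=(-1)^kT^{-X_0}x,\qquad v=(-1)^jT^{-Y_0}y.$$
On $[-3,-\frac32]\times[\frac14,1]$ we have $F=1+u-uv+o(1)$. This gives an arc over $-3\le u\le-\frac32$, on which
$$v=1+\frac1u+o(1),\qquad\lambda=-\frac1{1+u}+o(1).\tag{4}$$

Along the arc, $\lambda$ is positive and bounded away from $0$ and $\infty$, and $xy$ has sign $-\sigma$. Put $\mu=1-\lambda$. By (1), $p=-\mu x/\lambda$ and $q=\mu y$. Hence, wherever $\mu\neq0$,
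$$\sigma pq>0,\qquad \operatorname{Log}(p,q)=(X_0,Y_0)+\log_T|\mu|\cdot(1,1)+o(1).$$
The function $\mu$ runs continuously from $\frac12+o(1)$ to $-1+o(1)$, and its two signs give opposite quadrants. The intermediate value theorem now gives (b).

(c) Let $e=[X_1,X_2]\times\{Y_0\}$. The triangle to the left of the dual segment has third vertex $(j-1,k)$. The triangle to the right has third vertex $(j+1,k+\theta)$, where $\theta=0$ for an ear and $\theta=1$ otherwise. Put
$$v=(-1)^{j+1}T^{-Y_0}y,\qquad\alpha=T^{-X_2}x,\qquad\beta=T^{X_1}/x,\qquad\varepsilon=(-1)^k.$$
Up to constant factors $1+o(1)$, the four terms of $F$ from these two triangles are
$$1,\qquad-v,\qquad\varepsilon\beta,\qquad\varepsilon\alpha v^\theta.$$

Work on the region (2), with the present $v$. There $\alpha,\beta\to0$. Consider any other term, coming from an exponent $(j',k')$.

- If $j'=j$, the term is $o(1)$ and does not depend on $x$.
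- If $j'>j$, the term is $o(|\alpha|)$. Indeed, $\ell_{j'k'}-\ell_{j+1,k+\theta}$ is negative at the right end of $e$ and is nondecreasing in $X$.
- If $j'<j$, the term is $o(|\beta|)$, by the same argument at the left end.

So there are two arcs, one for each sign of $x$, on which $v=1+o(1)$. On them
$$y\partial_yF=-1+o(1),\qquad x\partial_xF=\varepsilon\alpha(1+o(1))-\varepsilon\beta(1+o(1)).$$
Thus $\lambda\to0$, and (1) gives, uniformly along each arc,
$$q\sim y\sim(-1)^{j+1}T^{Y_0},\qquad
\frac\varepsilon p=(1+o(1))\,\frac{T^{X_1}}{x^2}-(1+o(1))\,T^{-X_2}.\tag{5}$$

The function $\varepsilon/p=\varepsilon\lambda/(x(\lambda-1))$ is continuous along the arc. At one end it is asymptotic to $T^{-X_1-2\eta}$, and at the other to $-T^{-X_2}$. By the intermediate value theorem, the arc traces $(X_1+2\eta,\infty)\times\{Y_0\}$ with $\operatorname{sign}p=\varepsilon$. It also traces $(X_2,\infty)\times\{Y_0\}$ with $\operatorname{sign}p=-\varepsilon$. This proves (c). Exchanging the coordinates gives (d).

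Finally, the two arcs of one edge lie in different quadrants of the $(x,y)$-plane. For different edges or vertices, the sets $\operatorname{Log}(x,y)$ converge to disjoint compact subsets of $\Gamma$. So the arcs are disjoint for large $T$. ∎

**Lemma 2.** *Suppose two arcs trace $L$ and $L'$ in the same quadrant, and $L$ and $L'$ cross transversally at $z$. Then for large $T$ the arcs have a common tangent $(p,q)$ with $\operatorname{Log}(p,q)\to z$.*

*Proof.* Choose affine coordinates centred at $z$ with $[-1,1]\times\{0\}\subset L$ and $\{0\}\times[-1,1]\subset L'$. Let $g,g'\colon[0,1]\to\mathbb R^2$ be the paths that follow these two segments.

Consider the map $(s,s')\mapsto g(s)-g'(s')$. For large $T$, its first coordinate has opposite signs on the sides $s=0$ and $s=1$. Its second coordinate has opposite signs on the sides $s'=0$ and $s'=1$. By the Poincaré–Miranda theorem, the map has a zero.

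So the two paths meet, necessarily within $o(1)$ of $z$. Since $\operatorname{Log}$ is injective on the quadrant, the two tangent lines coincide. ∎

**Proposition 3.** *Each of the following transverse crossings gives the stated number of pairs of arcs with a common tangent. Crossings with an edge are understood to be in its interior.*

| | crossing | pairs |
|---|---|---|
| R1 | a horizontal ray with a vertical ray | 4 |
| R2 | a horizontal or vertical ray with a slanted edge, or with the ray of a vertex | 2 |
| R3 | the ray of a vertex with a slanted edge of the same sign | 2 |
| R4 | within one strip, the ray of $H_s$ with $H'_{s+1}$, or the ray of $H'_s$ with $H_{s+1}$ | 4 |

*Proof.* We compare the quadrants in Lemma 1 and apply Lemma 2.

R1. The arcs of the horizontal edge prescribe only the sign of $q$, and those of the vertical edge only the sign of $p$. All $2\cdot2$ pairs share a quadrant.

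R2. Exactly one of the two quadrants with $\sigma pq>0$ has the sign prescribed by the horizontal or vertical edge. One arc of the slanted edge or vertex uses this quadrant. It pairs with both arcs of the horizontal or vertical edge.

R3. The arc of the vertex shares a quadrant with each of the two arcs of the edge.

R4. Let $M_s=(j,k)$. The edge $H_s$ is dual to $[(j,k),(j,k+1)]$, so its ray is traced in both quadrants with $\operatorname{sign}q=(-1)^{j+1}$. The edge $H'_{s+1}$ is dual to $[(j+1,k+1),(j+2,k+1)]$. By Lemma 1(d), it is traced in a quadrant with $\operatorname{sign}q=(-1)^{j+1}$ as well. So all four pairs share a quadrant. The other case is symmetric. ∎

The arcs are disjoint, and each bitangent of the generic curve $C_T$ has exactly two contact points. Therefore **different unordered pairs of arcs give different real bitangents.** It remains to find $t_{\mathbb C}(d)$ such pairs.

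## 4. The count

### Inside one strip

**Proposition 4.** *The edges and vertices belonging to $S_\delta$, including its long edges, give $16n^2-10n$ pairs of arcs with a common tangent if $\delta\ne0$. They give $16n^2-20n+4$ such pairs if $\delta=0$.*

*Proof.* If $n=0$, then $\delta\ne0$ and there is nothing to prove. Let $n\ge1$, and use coordinates with origin $O_\delta$.

Put $\iota=1$ if $\delta>0$ and $\iota=0$ otherwise. Put $\iota'=1$ if $\delta<0$ and $\iota'=0$ otherwise. Thus $A_s$ and $H_s$ exist for $1-\iota\le s\le n$, while $A'_s$ and $H'_s$ exist for $1-\iota'\le s\le n$. We list six families of crossings.

**1.** For $1\le s\le n-1$, the rays of $H_s$ and $H'_s$ cross at $(b_s,b_s)$, because $b_s>a_{s+1}$. By R1 this gives $4(n-1)$ pairs.

**2.** Let $0\le i<s\le n-1$. The short edge $B_iB'_i$ is
$$\{X+Y=a_{i+1}+b_i,\ |X-Y|\le c_i\}.$$
The rays of $B_s$ and $B'_s$ lie on the lines $X-Y=\mp c_s$ and start at a larger value of $X+Y$. By (III), both cross this edge. All the signs involved are $(-1)^{d-1}$. By R3 this gives $4\binom n2$ pairs.

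**3.** For $1-\iota\le s\le n-1$, the ray of $H_s$ crosses
$$H'_{s+1}=\{b_{s+1}\}\times[a_{s+1},a_{s+2}],$$
because $a_{s+1}<b_s<a_{s+2}$. By R4 this gives $4(n-1+\iota)$ pairs.

**4.** Let $1-\iota\le i<s\le n$. The long edge at $A_i$ lies on the line $X+Y=a_i+b_i$. Along it, $Y-X$ runs from $b_i-a_i$ to at least $8K-W>W$. The ray of $A_s$ lies on the line $Y-X=b_s-a_s\le W$ and starts at a larger value of $X+Y$. By (II), it crosses this edge. Both signs are $(-1)^d$. By R3 this gives $2\binom{n+\iota}2$ pairs.

**5.** Let $1-\iota\le i<s\le n-1$. By (I), the points $B_s$ and $B'_s$ lie above the line $Y=b_i$. Their rays meet this line at $X=b_i\mp c_s$. By (III), $b_i-c_s>b_i-c_i=a_{i+1}$, so both points lie on the ray of $H_i$. By R2 this gives $4\binom{n-1+\iota}2$ pairs.

**6.** Let $1\le s\le n$. Let $e$ be either $G_i$ with $1\le i<s$, or $H_i$ with $1-\iota\le i\le s-2$. By (I), the height $Y$ of $e$ satisfies $0\le Y<a_s$. The ray of $A'_s$ reaches this height at
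$$X=Y+b_s-a_s.$$
This point lies on the ray of $e$. Indeed, for $e=G_i$ we have $Y=a_i$, so $X>b_i$ by (II). For $e=H_i$ we have $X>Y=b_i>a_{i+1}$.

The long edge at $A'_s$ descends to a negative height. It reaches the height $Y$ at $X=b_s+a_s-Y$, which is still further to the right. So the ray of $e$ crosses both the ray of $A'_s$ and this long edge. By R2 we obtain $4\binom n2+4\binom{n-1+\iota}2$ pairs.

Families 1 and 2 give $2n^2+2n-4$ pairs. Families 3–6 give
$$
E(\iota)=4(n-1+\iota)+2\binom{n+\iota}2+8\binom{n-1+\iota}2+4\binom n2
$$
pairs, that is,
$$E(0)=7n^2-11n+4,\qquad E(1)=7n^2-n.$$
The mirror images of families 3–6, obtained by exchanging primed and unprimed letters, give $E(\iota')$ further pairs.

No pair of edges or vertices has been used twice. The total is $2n^2+2n-4+E(\iota)+E(\iota')$, which is the stated number. ∎

### Between two strips

Let $\delta<\delta'$, with corresponding parameters $n$ and $n'$. The box of $S_{\delta'}$ lies strictly to the right of and below the box of $S_\delta$. So every horizontal ray from the box of $S_\delta$ crosses every vertical ray from the box of $S_{\delta'}$.

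Write $[\,\cdot\,]$ for the indicator of a condition. The first box has $2n+[\delta>0]$ bounded horizontal edges, and the second has $2n'+[\delta'<0]$ bounded vertical edges. The two indicators cannot both equal $1$. By R1, the number of pairs obtained is
$$16nn'+8n'\,[\delta>0]+8n\,[\delta'<0].\tag{6}$$

All the pairs found are distinct. Only long edges belong to two strips, and we pair a long edge only with a vertex or edge that belongs to a single strip. The pairs in (6) involve no long edges and come from two different strips.

### Proof of Theorem A

Put
$$N=\lfloor d/2\rfloor,\qquad P_1=\sum_{n=0}^{N-1}n=\binom N2,\qquad P_2=\sum_{n=0}^{N-1}n^2.$$
For either parity of $d$, the strips with $\delta>0$ have $n=N-1,\dots,1,0$, in order of increasing $|\delta|$. The same holds for the strips with $\delta<0$.

By Proposition 4, these $2N$ strips contribute $32P_2-20P_1$ pairs. Summing (6) over pairs of them gives
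$$16\,(2P_1^2-P_2)+16\sum_{n=0}^{N-1}n(N-1-n)=32P_1^2+16(N-1)P_1-32P_2 .$$
The total is
$$32P_1^2+(16N-36)P_1=2N(N-1)(4N^2-9)=t_{\mathbb C}(2N).$$
This is the required number when $d$ is even.

If $d=2N+1$, there is also the central strip, with $n=N$. It contributes $16N^2-20N+4$ pairs by Proposition 4, and $32NP_1=16N^2(N-1)$ pairs by (6). The total becomes
$$t_{\mathbb C}(2N)+16N^3-20N+4=2(N-1)(N+2)(4N^2-1)=t_{\mathbb C}(2N+1).$$

So for large $T$ the curve $C_T$ has $t_{\mathbb C}(d)$ distinct real bitangents with real contact points. By Plücker's formula, these are all its bitangents. Klein's formula then gives $d(d-2)$ real flexes.

Finally, the topology of $C_T(\mathbb R)$ is given by Viro's patchworking theorem [IV]. In the quadrant with $\operatorname{sign}x=(-1)^{k+1}$ and $\operatorname{sign}y=(-1)^{j+1}$, the term of exponent $(j,k)$ has sign opposite to those of all its neighbours in the triangulation. So each of the $\binom{d-1}2$ interior lattice points gives an oval in $(\mathbb R^*)^2$. A further component meets the coordinate axes. This attains Harnack's bound $\binom{d-1}2+1$. ∎

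In low degrees the count reads as follows.

| $d$ | inside strips | between strips | total |
|---|---|---|---|
| 4 | $6+6$ | 16 | 28 |
| 5 | $6+28+6$ | 80 | 120 |
| 6 | $6+44+44+6$ | 224 | 324 |
| 7 | $6+44+88+44+6$ | 512 | 700 |

## 5. Proof of Theorem B

The values of $\varphi$ at lattice points, the vertices of $\Gamma$ and the crossing points used above are all rational. Choose a positive integer $D$ such that all these values and coordinates lie in $\frac2D\mathbb Z$, and put $T=\tau^{-D}$.

Then $f_T$ defines a curve $C$ over $\mathbb Q(\tau)$. It is generic, because its specialization at $\tau=1$ is generic. Its $t_{\mathbb C}(d)$ pairs of contact points have coordinates algebraic over $\mathbb Q(\tau)$, so they are given by convergent Puiseux series in $\tau$. Evaluating these series at small $\tau>0$ gives all the pairs of contact points of $C_T$.

Fix one of the $t_{\mathbb C}(d)$ pairs of arcs found in Section 4, with crossing point $z$. There are finitely many Puiseux pairs. So one of them gives the common tangent of Lemma 2 along a sequence $\tau\to0$. Along this sequence $\operatorname{Log}(p,q)\to z$, and we can read off the leading terms from Lemma 1. For each of the two contact points $(x,y)$, one of the following cases or its mirror image applies.

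- **$z$ is on the ray of a horizontal edge.** Then $1/p=o(T^{-X_2})$. By (5), $|x|\sim T^{(X_1+X_2)/2}$ and $|y|\sim|q|\sim T^{Y_0}$.
- **$z$ is on the horizontal edge itself.** Then $T^{-X_2}=o(1/|p|)$. By (5), $x^2\sim|p|\,T^{X_1}$ and $|y|\sim|q|\sim T^{Y_0}$.
- **$z$ is on the ray of a vertex.** Then $\mu\to0$. By (4), $(u,v)\to(-2,\frac12)$. So $|x|\sim2T^{X_0}$, $|y|\sim\frac12T^{Y_0}$ and $|p/q|\sim4T^{X_0-Y_0}$.
- **$z$ is on a slanted edge.** By (3), $x\sim p/2$, $y\sim q/2$ and $|pq|\sim4T^Z$.

At every crossing, therefore, two of the four quantities $|p|$, $|q|$, $|p/q|$, $|pq|$ have leading coefficients that are integer powers of $4$. It follows that $p$ and $q$ have rational leading coefficients.

The second case is the only one that needs a further square root. It occurs only in R4, where $|p|$ and $|q|$ both have leading coefficient $1$. By the choice of $D$, each coordinate of both contact points thus has leading term $c\tau^m$ with $c\in\mathbb Q^*$ and $m\in\mathbb Z$.

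The leading terms of a contact point determine its arc. The exponents give either a vertex of $\Gamma$ or an interior point of an edge, and the signs distinguish the two arcs of an edge. Hence our $t_{\mathbb C}(d)$ pairs of arcs give Puiseux pairs with pairwise different leading terms, and these are all the pairs of contact points of $C$. The two points of a pair also have different leading terms.

The absolute Galois group of the complete field $\mathbb Q((\tau))$ preserves the valuation and fixes each $c\tau^m$. It therefore preserves all these leading terms. Since it permutes the pairs of contact points, it fixes each pair and each of its two points. So all contact points, and hence all bitangents, are defined over $\mathbb Q((\tau))$.

For the last assertion, let $V$ be the $\mathbb Q$-variety parametrizing a generic curve of degree $d$ together with an ordered list of its $t_{\mathbb C}(d)$ bitangents and their contact points. We have shown that $V(\mathbb Q((\tau)))\neq\varnothing$. A large field $F$ is existentially closed in $F((\tau))$ [Po, Proposition 1.1]. That is, every $F$-variety with an $F((\tau))$-point has an $F$-point. So $V(F)\ne\varnothing$ for every large field $F$ of characteristic zero. ∎

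## 6. Remarks

**Comparison with Yuran's formula.** For the polygon $P=S_\delta$, the bitangent formula of [Yu] reduces to
$$\operatorname{Area}(P^\vee)-10\operatorname{Area}(P)+9,$$
where $P^\vee$ is the dual polygon described there. For $\delta\neq0$, the areas of $P$ and $P^\vee$ are $2n+1$ and $16n^2+10n+1$. For $\delta=0$ they are $2n+\frac12$ and $16n^2$. The resulting values are exactly those of Proposition 4. The proofs above do not use this agreement.

**What remains open.** Problem 1.1 of [BBG] also asks which integers below the maximum occur as numbers of real bitangents. We do not determine that set.
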